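\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:points}}
\newtheorem*{thmB}{Theorem \ref{thm:curves}}
\newtheorem*{thmC}{Theorem \ref{thm:walls}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\FS}{\mathfrak{S}}
\newcommand{\FU}{\mathfrak{U}}
\newcommand{\FC}{\mathfrak{C}}
\newcommand{\FD}{\mathfrak{D}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}

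\title{Point objects and central charges of Bridgeland stability conditions on surfaces of positive geometric genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A smooth rational curve of negative self-intersection on a surface $X$ gives a wall in $\Stab(X)$. Across it, the polarization stops being nef and the moduli space of point objects changes. For most surfaces little is known beyond the first few walls.

We prove two results about every stability condition, in every connected component, on a surface with $p_g>0$. First, each class $[\CO_x]\in K_0(X)$ contains a semistable object. Second, if $X$ is minimal, the divisor class determined by the central charge is big and has positive degree on every integral curve that is not a smooth rational curve. In particular, it is ample if $X$ has no smooth rational curve.
\end{abstract}

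\section{Introduction}

Throughout, $X$ is a smooth complex projective surface, and $\Stab(X)$ is the manifold of numerical stability conditions on $\CD^b(X)$ with the support property \cite{Bri07}. Its best understood part is the geometric chamber \cite{Bri08,AB}. There the skyscraper sheaves $\CO_x$ are stable, and the central charge determines an ample class on $X$.

Several ways of leaving this chamber are known. Toda \cite{Tod14} obtained the contraction of a $(-1)$-curve by wall-crossing. For a smooth rational curve $C$ with $C^2=-n\leq-2$, Tramel and Xia \cite{TX} found a wall on which the degree of $C$ becomes zero. Beyond it, the moduli space $M_\sigma([\CO_x])$ acquires a component $\BP^{n-1}$. Vilches \cite{Vil1,Vil2} extended this to configurations of rational curves.

These results concern a neighbourhood of the geometric chamber. They raise two questions about the rest of $\Stab(X)$. Can $M_\sigma([\CO_x])$ become empty? Which curves can acquire degree zero or negative degree?

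One can answer such questions when all stability conditions can be described. They are all geometric if the Albanese map is finite \cite{FLZ}. Dutta and Vilches \cite{DV} treat certain fibrations over curves of positive genus. For K3 surfaces, Ouchi \cite{Ou} shows that every component is the image of Bridgeland's component under an autoequivalence. These methods use either the Picard variety or the Calabi--Yau property, so they do not reach, for example, a quintic surface. There it is not known whether $\Stab(X)$ is connected, and for threefolds connectedness can fail \cite{Nor}.

We answer the first question for all surfaces with $p_g>0$, and the second for all minimal ones, without a description of $\Stab(X)$. The first answer is in Section \ref{sec:points}.

\begin{thmA}
Suppose $p_g(X)>0$. There is a continuous function $\sigma\mapsto\phi_\sigma$ on $\Stab(X)$ with the following property. For every $\sigma$ and every $x\in X$, some $\sigma$-semistable object of phase $\phi_\sigma$ has class $[\CO_x]$ in $K_0(X)$.
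\end{thmA}

Thus the moduli space of point objects is never empty. Its dimension is always at least two (Corollary \ref{cor:dim}). Moreover $Z(\CO_x)\neq0$, so every central charge can be written uniquely as
\begin{equation}\label{eq:Z}
Z=-Z(\CO_x)\bigl(-\ch_2+(\beta_\sigma+i\omega_\sigma)\cdot\ch_1+z_\sigma\ch_0\bigr),
\qquad \beta_\sigma,\omega_\sigma\in\NS(X)_\BR,\quad z_\sigma\in\BC .
\end{equation}
Up to the scalar, this is the shape of the central charges in \cite{TX}. In Section \ref{sec:curves} we study $\omega_\sigma$.

\begin{thmB}
Suppose $p_g(X)>0$. Let $C\subset X$ be a reduced connected curve with $p_a(C)\geq1$, disjoint from the curves contracted by the map to the minimal model. Then for every $\sigma\in\Stab(X)$ there is a $\sigma$-semistable object of class $[\CO_C]$ in $K_0(X)$, and $\omega_\sigma\cdot C>0$.
\end{thmB}

On a minimal surface, the curves considered by Tramel and Xia are therefore the only ones that can lose their positivity anywhere in $\Stab(X)$.

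\begin{thmC}
Let $X$ be minimal with $p_g(X)>0$.
\begin{enumerate}
\item For every $\sigma$, the class $\omega_\sigma$ is big. The integral curves $C$ with $\omega_\sigma\cdot C\leq0$ form finitely many disjoint finite trees of smooth rational curves.
\item An integral curve $C$ satisfies $\omega_\sigma\cdot C\leq0$ for some $\sigma$ if and only if $C\cong\BP^1$.
\item The image of $\sigma\mapsto\beta_\sigma+i\omega_\sigma$ equals $\NS(X)_\BR+i\,\mathrm{Amp}(X)$ if and only if $X$ contains no smooth rational curve.
\end{enumerate}
\end{thmC}

The proofs deform the category while keeping the central charge fixed. Section \ref{sec:generic} shows that a stability condition passes to the generic fibre of a formal deformation. We apply this twice. First we deform along a class in $H^2(X,\CO_X)$, which removes all sheaves of positive rank. The stability condition then restricts to objects supported away from a finite set $W$. Next we deform the open surface $X\setminus W$. It has many more deformations than $X$, and for minimal $X$ a sufficiently general one has no complete rational curve.

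Section \ref{sec:generic} adapts Langton's algorithm \cite{Lan}, which was extended to complexes in \cite{AP,BLMNPS}. Spreading a stability condition from a special fibre is also a theme of work of Li, Macr\`i, Perry, Stellari and Zhao on smooth proper families. Formal deformations were used to simplify the derived category of a K3 surface by Huybrechts, Macr\`i and Stellari \cite{HMS}, and deformations along $H^2(X,\CO_X)$ are studied in \cite{Tod09}.

We do not determine the possible values of $z_\sigma$, or decide whether $\Stab(X)$ is connected.

\section{Background}

Let $\CD$ be a triangulated category, and let $\mathrm{cl}\colon K_0(\CD)\to\Lambda$ be a homomorphism to a lattice of finite rank. Fix a norm on $\Lambda_\BR$.

\begin{defn}
A stability condition $\sigma=(Z,\CP)$ consists of a homomorphism $Z\colon\Lambda\to\BC$ and full additive subcategories $\CP(\phi)$, for $\phi\in\BR$, satisfying the following conditions.
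\begin{enumerate}
\item $\CP(\phi+1)=\CP(\phi)[1]$, and $\Hom(\CP(\phi),\CP(\psi))=0$ for $\phi>\psi$.
\item Every nonzero object has a finite filtration with factors in $\CP(\phi_1),\dots,\CP(\phi_r)$, where $\phi_1>\dots>\phi_r$. This is its Harder--Narasimhan (HN) filtration.
\item There is $c>0$ such that every nonzero $E\in\CP(\phi)$ has $Z(E)\in\BR_{>0}e^{i\pi\phi}$ and $\|\mathrm{cl}(E)\|\leq c|Z(E)|$.
\end{enumerate}
\end{defn}

Write $\phi^+(E)$ and $\phi^-(E)$ for the largest and smallest HN phases. The mass $m(E)$ is the sum of $|Z|$ over the HN factors. By (3), semistable objects of bounded mass have only finitely many classes. In particular, the masses of nonzero objects are bounded away from zero, and the abelian categories $\CP(\phi)$ have finite length. For an exact triangle $A\to E\to B$ we have
\begin{equation}\label{eq:mass}
\begin{gathered}
\phi^+(E)\leq\max(\phi^+(A),\phi^+(B)),\qquad \phi^-(E)\geq\min(\phi^-(A),\phi^-(B)),\\
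m(E)\leq m(A)+m(B).
\end{gathered}
\end{equation}
The last inequality is \cite[Proposition 3.3]{Ike}.

For $\Stab(X)$, the lattice $\Lambda$ is the numerical Grothendieck group. The map $\Stab(X)\to\Hom(\Lambda,\BC)$ is a local homeomorphism \cite{Bri07,Bay}. The group $\BC$ acts on $\Stab(X)$ by rescaling $Z$ and translating phases.

\section{Construction of a stability condition on the generic fibre}\label{sec:generic}

Let $k$ be a field of characteristic zero, $R=k[[t]]$ and $K=k((t))$. Let $S$ be a smooth quasi-projective surface over $k$. Fix
\begin{itemize}
\item a smooth formal $R$-scheme $\FS$ with special fibre $i\colon S\to\FS$;
\item a \v{C}ech $2$-cocycle $\gamma$ with values in $1+t\CO_\FS$;
\item a family $\Phi$ of closed subsets of $S$, proper over $k$, which is stable under finite unions and passage to closed subsets.
\end{itemize}
Let $\CD=\CD^b_\Phi(S)$ consist of the complexes with support in $\Phi$. In the derived category of $\gamma$-twisted $\CO_\FS$-modules, let $\CD_R$ consist of the bounded complexes with coherent cohomology supported in $\Phi$.

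Since $\gamma\equiv1$ modulo $t$, we have derived functors $i^*\colon\CD_R\to\CD$ and $i_*\colon\CD\to\CD_R$, with $i^*$ left adjoint to $i_*$. As for any principal Cartier divisor, the unit and counit fit into exact triangles
\begin{equation}\label{eq:div}
E\xrightarrow{t}E\to i_*i^*E,\qquad F[1]\to i^*i_*F\to F .
\end{equation}
By Nakayama's lemma, $E$ and $i^*E$ have the same support. Supports are proper, so the $R$-modules $\Hom(E,E')$ are finitely generated \cite[3.4.2]{EGA}. The first triangle embeds $\Hom(E,E')/t$ in $\Hom(i^*E,i^*E')$. Hence
\begin{equation}\label{eq:nak}
\Hom(i^*E,i^*E')=0\quad\Longrightarrow\quad\Hom(E,E')=0 .
\end{equation}

The generic fibre $\CD_K$ is the quotient of $\CD_R$ by the complexes with $t$-power torsion cohomology. Its morphism spaces are $\Hom(E,E')\otimes_RK$. A \emph{model} of an object of $\CD_K$ is an object of $\CD_R$ that becomes isomorphic to it. The torsion complexes are generated by the image of $i_*$, and $[i^*i_*F]=0$ by \eqref{eq:div}. So there is a specialization map
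$$\mathrm{sp}\colon K_0(\CD_K)\to K_0(\CD),\qquad[E]\mapsto[i^*E].$$

Fix a stability condition $\sigma=(Z,\CP)$ on $\CD$.

\begin{lem}\label{lem:langton}
Suppose $E\in\CD_R$ is nonzero in $\CD_K$. There are a model $E'$ of $E$ and an exact triangle $\mathcal A\to E'\to\mathcal B$ in $\CD_R$ such that $i^*\mathcal A\to i^*E'$ is the first step of the HN filtration of $i^*E'$. Moreover $m(i^*E')\leq m(i^*E)$, and the HN phases of $i^*E'$ lie in $[\phi^-(i^*E),\phi^+(i^*E)]$.
\end{lem}

\begin{proof}
Put $E_0=E$. Given $E_n$, let $A_n\to i^*E_n\to B_n$ be the triangle in which $A_n$ is the first HN factor, of phase $\phi_n$. Use adjunction to define a new model by the triangle
$$E_{n+1}\to E_n\to i_*B_n .$$
Apply the octahedral axiom to $i^*E_n\to i^*i_*B_n\to B_n$. By \eqref{eq:div}, this gives a triangle
\begin{equation}\label{eq:swap}
B_n\to i^*E_{n+1}\to A_n ,
\end{equation}
and the transition map is the composition $i^*E_{n+1}\to A_n\to i^*E_n$.

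By \eqref{eq:mass}, the sequences $m(i^*E_n)$ and $\phi_n$ are nonincreasing, and $\phi^-(i^*E_n)$ is nondecreasing. The $A_n$ therefore have finitely many classes and bounded phases. So $\phi_n$ is eventually a constant $\phi$. For large $n$ and $T\in\CP(\phi)$ we have $\Hom(T,B_n)=0$, and \eqref{eq:swap} gives an injection
$$\Hom(T,A_{n+1})=\Hom(T,i^*E_{n+1})\hookrightarrow\Hom(T,A_n).$$
Thus $A_{n+1}\to A_n$ is a monomorphism in $\CP(\phi)$. As this category has finite length, the map is an isomorphism for all $n\geq n_0$, for some $n_0$. Put $E'=E_{n_0}$ and $A=A_{n_0}$. The tower $(i^*E_n)$ is pro-isomorphic to the constant tower $A$.

Let $\mathcal A$ be the homotopy limit of the $E_n$ in the derived category of all twisted modules. The functor $i^*$ commutes with products, because $i_*i^*$ is the cone of $t$, and $i_*$ is conservative and commutes with products. Hence $i^*\mathcal A\to i^*E'$ is identified with $A\to i^*E'$.

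It remains to check that $\mathcal A\in\CD_R$. Let $V$ be an affine open set on which the twist is trivialized, and put $M=R\Gamma(V,\mathcal A)$. This complex is derived $t$-complete, since it is the homotopy limit of the $R\Gamma(V,E_n)$. So each $H^j(M)$ is derived $t$-complete. Also $H^j(M)/t$ embeds in $H^j(V,A)$. By Nakayama's lemma for derived complete modules, $H^j(M)$ is finitely generated over $\CO_\FS(V)$, and is zero for all but finitely many $j$. For an affine $V'\subset V$, the map
$$M\otimes^L_{\CO_\FS(V)}\CO_\FS(V')\to R\Gamma(V',\mathcal A)$$
is a map of derived complete complexes which is an isomorphism modulo $t$. It is therefore an isomorphism. So $\mathcal A$ has bounded coherent cohomology, and its support is that of $A$.
\end{proof}

\begin{thm}\label{thm:generic}
Let $\CP_K(\phi)\subset\CD_K$ consist of the objects having a model $E$ with $i^*E\in\CP(\phi)$. Then $\sigma_K=(Z,\CP_K)$ is a stability condition on $\CD_K$ with respect to $\mathrm{cl}\circ\mathrm{sp}$. For any $E\in\CD_R$, its HN phases in $\CD_K$ lie in $[\phi^-(i^*E),\phi^+(i^*E)]$.
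\end{thm}

\begin{proof}
Condition (1) follows from \eqref{eq:nak}, and condition (3) is inherited from $\sigma$. We prove the existence of HN filtrations, with the stated bounds, by induction on $m(i^*E)$. Take the triangle of Lemma \ref{lem:langton}. Then $\mathcal A$ is $\sigma_K$-semistable of some phase $\phi$, and
$$m(i^*\mathcal B)\leq m(i^*E)-m(i^*\mathcal A).$$
The mass thus drops by at least a fixed positive amount. By induction, $\mathcal B$ is zero in $\CD_K$, or has an HN filtration with phases in $[\phi^-(i^*E),\phi)$. Placing $\mathcal A$ first gives the HN filtration of $E$.
\end{proof}

\section{Destabilizing triangles supported on curves}

In this section $S$ is a smooth surface over a field of characteristic zero. It may be algebraic, or the rigid analytic generic fibre of a formal scheme as above. All complexes have bounded coherent cohomology, with projective support of dimension at most one. In the rigid case, sheaves on these supports and their cohomology are algebraic by GAGA. An integral projective curve is called \emph{rational} if its normalization $\widetilde D$ has $H^1(\CO_{\widetilde D})=0$.

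For sheaves with such supports, $\Ext^p$ vanishes when $p>2$. We use the spectral sequence
\begin{equation}\label{eq:ss}
E_2^{p,q}=\bigoplus_j\Ext^p(H^j(A),H^{j+q}(B))\ \Longrightarrow\ \Hom(A,B[p+q])
\end{equation}
as in \cite{IU}. Its column $p=1$ survives to the limit. The first lemma is an analogue of the stability of points on a curve of positive genus \cite{Mac}.

\begin{lem}\label{lem:rational}
Let $A\to E\to B$ be an exact triangle with $\Hom(A,B[j])=0$ for all $j\leq0$.
\begin{enumerate}
\item Every connected component of $\Supp A\cup\Supp B$ meets $\Supp E$.
\item If $E=\CO_y$ for a closed point $y$, and $A,B\neq0$, then $y$ lies on a rational curve contained in $\Supp A$.
\end{enumerate}
\end{lem}

\begin{proof}
On a component disjoint from $\Supp E$, the complexes $A$ and $B[-1]$ have isomorphic nonzero direct summands. This contradicts $\Hom(A,B[-1])=0$ and proves (1).

For (2), suppose first that $A$ and $B$ are supported at $y$. Let $H^a(A)$ be the top cohomology sheaf of $A$, and $H^b(B)$ the bottom one of $B$. Then
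$$\Hom(A,B[b-a])=\Hom(H^a(A),H^b(B))\neq0,$$
so $b>a$. But then $H^a(\CO_y)$ and $H^b(\CO_y)$ are both nonzero, which is impossible.

By (1), there is therefore an integral curve $D\subset\Supp A$ through $y$. Choose $j$ with $D$ in the support of $F=H^j(A)$, and put $F'=H^{j-1}(B)$. The connecting map $F'\to F$ is an isomorphism away from $y$. By \eqref{eq:ss} we have $\Ext^1(F,F')=0$, and hence $H^1(\mathcal{H}om(F,F'))=0$.

Let $\nu\colon\widetilde D\to S$ be the normalization of $D$. Let $V$ be $\nu^*F$ modulo torsion, a nonzero vector bundle. Consider
$$\mathcal{H}om(F,F')\to\mathcal{E}nd(F)\to\nu_*\mathcal{E}nd(V)\xrightarrow{\mathrm{tr}}\nu_*\CO_{\widetilde D}.$$
The identity of $V$ has nonzero trace, so the cokernel of this composition has finite support. Its kernel has support of dimension at most one. It is therefore surjective on $H^1$, and $H^1(\CO_{\widetilde D})=0$.
\end{proof}

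The next lemma follows the method of \cite[Section 10]{Bri08}. Write $\ell_D(F)$ for the generic length of a sheaf $F$ along an integral curve $D$.

\begin{lem}\label{lem:length}
Let $D$ be an integral curve and $y\in D$ a closed point. Suppose that a full triangulated category of complexes on $S$ is embedded in a category with a stability condition. Suppose it contains an object $E$, the HN factors $G_1,\dots,G_r$ of $E$, and $\CO_y$, and that $\CO_y$ is semistable of phase $\phi$.
\begin{enumerate}
\item If $D\subset\Supp H^j(E)$, then $\phi^-(E)\leq\phi-j\leq\phi^+(E)+1$.
\item For all $j$, we have $\ell_D(H^j(E))=\sum_a\ell_D(H^j(G_a))$.
\end{enumerate}
\end{lem}

\begin{proof}
Represent $E$ over $\CO_{S,y}$ by a minimal complex of free modules. At a height one prime belonging to $D$, its $j$th cohomology is a nonzero torsion module. So the terms of degrees $j$ and $j-1$ are nonzero. Their ranks are the dimensions, over the residue field, of $\Hom(E,\CO_y[-j])$ and $\Hom(\CO_y,E[j+1])$. The nonvanishing of these two spaces gives (1).

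Let $A\to E\to B$ come from cutting the HN filtration, so that $\phi^-(A)>\phi^+(B)$. If $D$ lay in the supports of both $H^j(A)$ and $H^{j-1}(B)$, then (1) would give $\phi^-(A)\leq\phi-j\leq\phi^+(B)$. Hence all the connecting maps $H^{j-1}(B)\to H^j(A)$ vanish generically along $D$. Induction on $r$ gives (2).
\end{proof}

\section{Point objects}\label{sec:points}

From now on $p_g(X)>0$. Then $X$ is not uniruled. So it contains at most countably many rational curves, and every rational curve over an extension field of $\BC$ is the base change of one of these.

Choose a nonzero class $\alpha\in H^2(X,\CO_X)$, represented by a cocycle $a$. We apply Section \ref{sec:generic} with $k=\BC$ and $S=X$. We take $\FS$ to be the formal completion of $X_R$, we put $\gamma=\exp(ta)$, and we let $\Phi$ consist of all closed subsets. Thus $\CD=\CD^b(X)$ and $K=\BC((t))$.

\begin{lem}\label{lem:torsion}
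If $F$ is an $R$-flat coherent $\gamma$-twisted sheaf, then $F/tF$ has rank zero.
\end{lem}

\begin{proof}
Locally $F$ is a perfect complex whose rank $r$ is that of $F/tF$. Its determinant is a $\gamma^r$-twisted line bundle, so $\gamma^r$ is trivial in $H^2(X,\CO_\FS^*)$. We have $\CO_\FS^*=\CO_X^*\times(1+t\CO_\FS)$. Taking the coefficient of $t$ in the second factor gives $r\alpha=0$. Hence $r=0$.
\end{proof}

The annihilator of the cohomology of $E\in\CD_R$ is an untwisted coherent ideal. By Grothendieck's existence theorem \cite[5.1.4]{EGA}, it defines a closed subscheme of $X_R$. Its generic fibre defines the support $\Supp E\subset X_K$ of the object $E\in\CD_K$. By Lemma \ref{lem:torsion}, this has dimension at most one.

Let $W\subset X$ be a finite set which is the intersection of two ample curves. Let $\Phi_W$ consist of the closed subsets of $X_K$ whose closure in $X_R$ misses the subset $W$ of the special fibre. Let $\CT_W\subset\CD_K$ be the full subcategory of objects with support in $\Phi_W$.

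\begin{lem}\label{lem:chart}
There is an equivalence $\CT_W\cong\CD^b_{\Phi_W}(X_K)$. It preserves cohomology sheaves and supports, and identifies $\mathrm{sp}$ with the usual specialization to $K_0(X)$. Any finite set of objects of $\CD_K$ lies in some $\CT_W$.
\end{lem}

\begin{proof}
The set $U=X\setminus W$ is a union of two affine open sets, so $H^2(U,\CO_U)=0$. Thus $\gamma|_U$ is the coboundary of a cochain congruent to $1$ modulo $t$. This identifies twisted and untwisted complexes on $\FS$ whose support is a closed subset of $X$ contained in $U$, compatibly with $i^*$.

By formal GAGA, the untwisted ones are the complexes on $X_R$ with support disjoint from $W$. After inverting $t$, they embed fully faithfully in both $\CT_W$ and $\CD^b_{\Phi_W}(X_K)$. Both targets are generated by generic fibres of $R$-flat sheaves supported away from $W$. So both embeddings are equivalences.

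For the last claim, the supports of finitely many objects specialize into a curve in $X$. Choose $W$ disjoint from this curve.
\end{proof}

Two trivializations of $\gamma$ differ by a line bundle on their common domain. So each closed point $y\in X_K$ defines an object $\CO_y\in\CD_K$, independent of $W$ up to isomorphism. Its numerical class is a positive multiple of the class of a point of $X$.

Fix $\sigma\in\Stab(X)$, and let $\sigma_K$ be given by Theorem \ref{thm:generic}.

\begin{prop}\label{prop:sky}
The objects $\CO_y$, for closed points $y\in X_K$ lying on no rational curve, are $\sigma_K$-semistable of one common phase $\phi_\sigma$.
\end{prop}

\begin{proof}
The HN filtration of $\CO_y$ lies in some $\CT_W$. By Lemma \ref{lem:rational}(2), it has only one factor.

Given two such points $y,y'$, choose an integral curve $D\subset X_K$ through both. Regard $\CO_D$ as an object of some $\CT_W$. One of its HN factors $G$, of phase $\psi$ say, has $D\subset\Supp H^j(G)$ for some $j$. By Lemmas \ref{lem:chart} and \ref{lem:length}(1), the phases of $\CO_y$ and $\CO_{y'}$ lie in $[\psi+j,\psi+j+1]$. They are congruent modulo $2$, because the central charges lie on the same ray. So they are equal.
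\end{proof}

\begin{thm}\label{thm:points}
Suppose $p_g(X)>0$. There is a continuous function $\sigma\mapsto\phi_\sigma$ on $\Stab(X)$ with the following property. For every $\sigma$ and every $x\in X$, some $\sigma$-semistable object of phase $\phi_\sigma$ has class $[\CO_x]$ in $K_0(X)$.
\end{thm}

\begin{proof}
Choose a smooth curve of positive genus through $x$, and a nonconstant formal arc in it centred at $x$. The arc defines a point $y\in X(K)$ on no rational curve, and $\mathrm{sp}[\CO_y]=[\CO_x]$. By Proposition \ref{prop:sky}, $\CO_y$ has a model $E$ with $i^*E\in\CP(\phi_\sigma)$. The object $i^*E$ has class $[\CO_x]$.

For any $\tau\in\Stab(X)$, Theorem \ref{thm:generic} gives $\phi^-_\tau(i^*E)\leq\phi_\tau\leq\phi^+_\tau(i^*E)$. Both bounds tend to $\phi_\sigma$ as $\tau$ tends to $\sigma$.
\end{proof}

\begin{cor}\label{cor:dim}
Let $T$ be a scheme of finite type over $\BC$, and let $\mathcal E$ be a perfect complex on $T\times X$. Suppose its fibres include all $\sigma$-semistable objects of phase $\phi_\sigma$ with the numerical class of a point. Then $\dim T\geq2$.
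\end{cor}

\begin{proof}
Suppose $\dim T\leq1$. After reducing and normalizing, we may assume $T$ is smooth. Then $\ch_2(\mathcal E)$ is represented by a cycle of dimension at most one, whose projection to $X$ lies in a curve $Y$. By Theorem \ref{thm:points}, every class $[x]\in\mathrm{CH}_0(X)_\BQ$ is supported on $Y$. By Mumford's theorem, in the form of \cite{BS}, a surface whose $\mathrm{CH}_0(X)_\BQ$ is supported on a curve has $p_g=0$. This is a contradiction.
\end{proof}

The next proposition lets us replace $X$ by an open surface.

\begin{prop}\label{prop:restrict}
If $W$ meets no rational curve, then $\sigma_K$ restricts to a stability condition on $\CT_W$.
\end{prop}

\begin{proof}
Let $E\in\CT_W$. We must show that its HN factors lie in $\CT_W$. By Lemma \ref{lem:chart}, the whole filtration lies in some $\CT_{W'}$.

Let $D$ be a non-rational integral curve in the support of a factor. It has uncountably many closed points, so one of them lies on no rational curve. Proposition \ref{prop:sky} and Lemma \ref{lem:length}(2) give $D\subset\Supp E$. By Lemma \ref{lem:rational}(1), the support of each factor is then contained in the union of $\Supp E$ and finitely many rational curves. This union belongs to $\Phi_W$.
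\end{proof}

\section{Central charge of a curve}\label{sec:curves}

Let $\pi\colon X\to X_0$ be the map to the minimal model, and let $\Theta=\sum\Theta_a$ be its reduced exceptional divisor. Then
\begin{equation}\label{eq:K}
K_X=\pi^*K_{X_0}+\sum m_a\Theta_a,\qquad m_a>0,
\end{equation}
with $K_{X_0}$ nef. Let $C$ be a reduced connected curve disjoint from $\Theta$, with $p_a(C)\geq1$. We construct a deformation of an open subset of $X$ which smooths $C$ and removes all rational curves except the $\Theta_a$.

Choose a smooth ample curve $H_2$ of positive genus which contains the singular points of $C$ and is not a component of $C$. It meets $C$ and the rational curves of $X$ in a countable set. Choose another integral ample curve $H_1$ avoiding that set. Put
$$W=H_1\cap H_2,\qquad U_j=X\setminus H_j,\qquad U_{12}=U_1\cap U_2,\qquad U=X\setminus W .$$
Then $W$ meets neither $C$ nor any rational curve, and $C\cap U_2$ is smooth.

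Let $s$ be a new variable. Let $f$ be the canonical section of $\CO_X(C)$, and choose a section $g$ of $\CO_X(C)$ on $U_1$ which is nonzero at the singular points of $C$. There is a continuous $\BC[[s]]$-algebra automorphism $\theta$ of $\CO(U_{12})[[s]]$, equal to the identity modulo $s$, which takes the ideal of $f+sg$ to that of $f$ and preserves the ideal of each $\Theta_a$. Indeed, $U_{12}$ is affine and $C\cap U_{12}$ is smooth and disjoint from $\Theta$. So $\Gamma(U_{12},T_X(-\Theta))$ surjects onto the sections of the normal bundle of $C\cap U_{12}$. We can therefore build $\theta$ order by order from automorphisms $\exp(s^nu)$ with $u\in\Gamma(U_{12},T_X(-\Theta))$.

All these data are defined over a countable subfield $k_0\subset\BC$. Choose a basis $v_1,v_2,\dots$ of $\Gamma(U_{12},T_X(-C-\Theta))$ defined over $k_0$. Choose $c_1,c_2,\ldots\in\BC$ algebraically independent over $k_0$. Set
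$$v=\sum_{n\geq1}c_ns^nv_n,\qquad \rho=\exp(v)\circ\theta .$$

We keep $K=\BC((t))$ and put $L=K((s))$. Write $O_j=\CO(U_{j,K})[[s]]$ for $j=1,2,12$. Glue $\operatorname{Spf}O_1$ and $\operatorname{Spf}O_2$ along $\operatorname{Spf}O_{12}$, using the usual restriction on $O_2$, and the restriction followed by $\rho$ on $O_1$. The result is a smooth formal $K[[s]]$-scheme $\FU$ with special fibre $U_K$. Let $S$ be its rigid generic fibre over $L$.

Each $\Theta_a$ lifts to $\FU$; call its generic fibre $\Theta'_a$. The equations $f+sg$ and $f$ on the two charts define a flat lift $\FC$ of $C_K$. Call its generic fibre $C'$.

\begin{lem}\label{lem:smooth}
The curve $C'$ is smooth and geometrically connected, of genus $p_a(C)$.
\end{lem}

\begin{proof}
Near a singular point of $C$, the equation of $\FC$ is $h+s=0$, where $h=f/g$. Locally a power of $h$ lies in the ideal of its partial derivatives. So the non-smooth locus of $\FC$ over $K[[s]]$ is killed by a power of $s$, and $C'$ is smooth. The other claims follow from flatness and $h^0(\CO_C)=1$.
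\end{proof}

The next proof is a Kodaira--Spencer argument of the kind used for curves on generic hypersurfaces \cite{Cle}. The numbers $c_n$ serve as the parameters.

\begin{prop}\label{prop:norational}
Let $D\subset S$ be an integral curve whose closure $\FD\subset\FU$ is proper over $K[[s]]$. If $D$ is rational, then it is one of the $\Theta'_a$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:smooth}, it suffices to show that a curve $D$ different from $C'$ and the $\Theta_a'$ is not rational. Let $\nu\colon\widetilde D\to S$ be its normalization. Let $N$ be the quotient of $\nu^*T_S$ by the saturation of $T_{\widetilde D}$. Equivalently, $N$ is the image of
$$\nu^*T_S\to\mathcal{H}om(\nu^*I_D,\CO_{\widetilde D}).$$
We first prove that $H^1(N)=0$.

Choose derivations $\partial_n$ of $\BC$ over $k_0$ with $\partial_n(c_m)=\delta_{nm}$. Extend them coefficientwise to $K$ and $L$, and, using the $k_0$-structure, to the rings $O_j$. They commute with $\theta$, and $[\partial_n,v]=s^nv_n$. On the overlap, the derivations of the two charts differ by
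\begin{equation}\label{eq:KS}
\partial_n-\rho\,\partial_n\rho^{-1}=s^nw_n,\qquad
w_n=v_n+\tfrac12[v,v_n]+\tfrac16[v,[v,v_n]]+\cdots .
\end{equation}
Let $M\subset T_{\FU/K[[s]]}$ be the sheaf of vector fields vanishing on the lift of $C+\Theta$. Then $w_n$ is a section of $M$ on the overlap, and $w_n\equiv v_n$ modulo $s$.

The $K[[s]]$-module $H^1(\FD,M|_\FD)$ is finitely generated. Since there are two affine charts, it is a quotient of the module of sections of $M$ on the overlap. Modulo $s$, those sections are spanned by the $v_n$. By Nakayama's lemma, the classes of the $w_n$ generate $H^1(\FD,M|_\FD)$. The map $M|_D\to\nu_*N$ is generically surjective. So the classes of the $w_n$ span $H^1(N)$.

We show that these classes vanish. On the $j$th chart, $h\mapsto\nu^*(\partial_nh)$ is an $O_j[1/s]$-linear map on the ideal of $D$. It defines a section $e_j$ of $\mathcal{H}om(\nu^*I_D,\CO_{\widetilde D})$ over that chart. By \eqref{eq:KS}, $e_2-e_1$ is the image of $s^nw_n$. It is enough to check that $e_j$ is a section of $N$, and this can be done in completed local rings.

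Such a ring of $\widetilde D$ has the form $L'[[u]]$, with $L'$ finite over $L$. Extend $\partial_n$ to $L'$, and then coefficientwise to a derivation $\widetilde\partial$ of $L'[[u]]$. The map
$$\nu^*\circ\partial_n-\widetilde\partial\circ\nu^*\colon O_j[1/s]\to L'[[u]]$$
is an $L$-linear derivation. Its target is an inverse limit of modules of finite length, so it is given by a section of the completion of $\nu^*T_S$. On the ideal of $D$ it agrees with $e_j$. Thus $e_j$ is a section of $N$, and $H^1(N)=0$.

Let $D_0\subset X_K$ be the special fibre of $\FD$. By flatness, $\deg\nu^*T_S=-K_X\cdot D_0$ and $D_0\cdot\Theta_a=D\cdot\Theta_a'\geq0$. So \eqref{eq:K} gives $K_X\cdot D_0\geq0$. Since $\deg T_{\widetilde D}=2\chi(\CO_{\widetilde D})$, Riemann--Roch gives
$$0\leq\chi(N)=\deg N+\chi(\CO_{\widetilde D})\leq-K_X\cdot D_0-\chi(\CO_{\widetilde D}).$$
Hence $\chi(\CO_{\widetilde D})\leq0$, and $D$ is not rational.
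\end{proof}

Let $\sigma\in\Stab(X)$. By Lemma \ref{lem:chart} and Proposition \ref{prop:restrict}, it induces a stability condition $\sigma_K$ on
$$\CT_W\cong\CD^b_{\Phi_W}(X_K)=\CD^b_{\Phi_W}(U_K).$$
Apply Theorem \ref{thm:generic} again, with ground field $K$, formal scheme $\FU$, trivial twist and supports $\Phi_W$. We obtain a stability condition $\sigma_L$ on a category $\CD_L$.

The natural functor $\CD_L\to\CD^b_{\mathrm{coh}}(S)$ is fully faithful. Indeed, on each chart both sides compute morphisms between perfect complexes over $O_j[1/s]$, and Mayer--Vietoris gives the global statement. The support of an object is the generic fibre of a proper formal scheme of relative dimension at most one, so it is projective. The category contains $\CO_y$ for every point $y$ of such a support. Lemmas \ref{lem:rational} and \ref{lem:length} therefore apply to $\CD_L$.

\begin{prop}\label{prop:OC}
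The sheaves $\CO_y$ with $y\in C'$ are $\sigma_L$-semistable of a common phase $\phi$. The sheaf $\CO_{C'}$ is $\sigma_L$-semistable, with phase in $[\phi-1,\phi]$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:norational} and Lemma \ref{lem:rational}(2), every $\CO_y\in\CD_L$ with $y\notin\bigcup\Theta_a'$ is semistable. This includes all $y\in C'$.

Consider the HN factors of $\CO_{C'}$. By Lemma \ref{lem:length}(2), the only curves that can lie in their supports are $C'$ and the $\Theta'_a$. Since $C'$ is disjoint from the $\Theta'_a$, Lemma \ref{lem:rational}(1) shows that all the factors are supported on $C'$. By Lemma \ref{lem:length}(2) again, one factor $G$ has $C'\subset\Supp H^0(G)$, and the others have finite support.

Let $\psi$ be the phase of $G$. By Lemma \ref{lem:length}(1), the phases of the $\CO_y$ with $y\in C'$ lie in $[\psi,\psi+1]$. They are congruent modulo $2$. So they have a common value $\phi$, and $\phi-1\leq\psi\leq\phi$.

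All sheaves with finite support in $C'$ are then semistable of phase $\phi$. So any factor other than $G$ has the form $T[-j]$, where $T$ is such a sheaf, and has phase $\phi-j$. If the first factor has this form, then $\Ext^j(T,\CO_{C'})\neq0$. This forces $j\geq1$, so its phase is at most $\psi$, a contradiction. If the last factor has this form, then $\Ext^{-j}(\CO_{C'},T)\neq0$. This forces $j\leq0$, so its phase is at least $\psi$, again a contradiction. Hence $\CO_{C'}=G$.
\end{proof}

\begin{thm}\label{thm:curves}
Suppose $p_g(X)>0$. Let $C\subset X$ be a reduced connected curve with $p_a(C)\geq1$, disjoint from the curves contracted by the map to the minimal model. Then for every $\sigma\in\Stab(X)$ there is a $\sigma$-semistable object of class $[\CO_C]$ in $K_0(X)$, and $\omega_\sigma\cdot C>0$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:OC}, $\CO_{C'}$ has a model whose reduction is $\sigma_K$-semistable, of class $[\CO_{C_K}]$. That object in turn has a model whose reduction is $\sigma$-semistable, of class $[\CO_C]$.

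The action of $\BC$ does not change $\omega_\sigma$, so we may assume $Z(\CO_x)=-1$. Then the phase $\phi$ in Proposition \ref{prop:OC} is an odd integer. As $\CO_{C'}$ has phase in $[\phi-1,\phi]$, we get
$$\omega_\sigma\cdot C=\operatorname{Im}Z(\CO_C)\geq0 .$$
This holds for every $\sigma$. The map $\sigma\mapsto\omega_\sigma$ is open, because $\sigma\mapsto Z$ is a local homeomorphism. Since $C$ is numerically nonzero, the inequality is strict.
\end{proof}

\section{Comparison with the walls constructed in \cite{TX}}

Let $C\cong\BP^1$ have $C^2\leq-2$. Let $H$ be a nef divisor with $H\cdot C=0$ and with positive degree on all other integral curves. In the notation of \eqref{eq:Z}, \cite[Sections 5 and 6]{TX} constructs $\sigma\in\Stab(X)$ with $\omega_\sigma=H$; see also \cite{Vil1}. This supplies the converse to Theorem \ref{thm:curves} for integral curves.

\begin{thm}\label{thm:walls}
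Let $X$ be minimal with $p_g(X)>0$.
\begin{enumerate}
\item For every $\sigma$, the class $\omega_\sigma$ is big. The integral curves $C$ with $\omega_\sigma\cdot C\leq0$ form finitely many disjoint finite trees of smooth rational curves.
\item An integral curve $C$ satisfies $\omega_\sigma\cdot C\leq0$ for some $\sigma$ if and only if $C\cong\BP^1$.
\item The image of $\sigma\mapsto\beta_\sigma+i\omega_\sigma$ equals $\NS(X)_\BR+i\,\mathrm{Amp}(X)$ if and only if $X$ contains no smooth rational curve.
\end{enumerate}
\end{thm}

\begin{proof}
A large multiple of any ample divisor $A$ contains a smooth connected curve of positive genus. So $\omega_\sigma\cdot A>0$ by Theorem \ref{thm:curves}, and $\omega_\sigma$ is pseudoeffective. As $\sigma\mapsto\omega_\sigma$ is open, $\omega_\sigma$ is big. It is thus the sum of an ample class and an effective class, and only finitely many integral curves have $\omega_\sigma\cdot C\leq0$. By Theorem \ref{thm:curves}, every connected union of these has arithmetic genus zero. This proves (1), and one direction of (2).

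Conversely, let $C\cong\BP^1$. Since $K_X$ is nef, $n=-C^2\geq2$. For $A$ ample, the divisor $H=nA+(A\cdot C)C$ has degree zero on $C$ and positive degree on every other integral curve. The construction of \cite{TX} gives $\sigma$ with $\omega_\sigma\cdot C=0$. This proves (2), and one direction of (3).

Finally, suppose $X$ has no smooth rational curve. By (1), every $\omega_\sigma$ is nef, and by openness it is ample. Each class $\beta+i\omega$ with $\omega$ ample occurs, because $-\int_Xe^{-\beta-i\omega}\ch$ is the central charge of a geometric stability condition \cite{AB,MS}.
\end{proof}

Theorem \ref{thm:walls}(1) rules out any autoequivalence acting by $(\ch_0,\ch_1,\ch_2)\mapsto(\ch_0,-\ch_1,\ch_2)$, since it would replace $\omega_\sigma$ by $-\omega_\sigma$. For K3 surfaces this recovers the main step of the orientation theorem of \cite{HMS}.

The hypothesis on $p_g$ cannot be omitted from Theorem \ref{thm:points}. On $\BP^2$, take a stability condition in which the three members of a full exceptional collection are the only stable objects up to shift, with phases distinct modulo $\mathbb Z$ \cite{Mac}. It has no semistable object with the class of a point.

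\begin{thebibliography}{BLMNPS}

\bibitem[AB]{AB} D.~Arcara and A.~Bertram. Bridgeland-stable moduli spaces for $K$-trivial surfaces. \emph{J. Eur. Math. Soc.} 15 (2013).

\bibitem[AP]{AP} D.~Abramovich and A.~Polishchuk. Sheaves of t-structures and valuative criteria for stable complexes. \emph{J. Reine Angew. Math.} 590 (2006).

\bibitem[Bay]{Bay} A.~Bayer. A short proof of the deformation property of Bridgeland stability conditions. \emph{Math. Ann.} 375 (2019).

\bibitem[BLMNPS]{BLMNPS} A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry and P.~Stellari. Stability conditions in families. \emph{Publ. Math. IH\'ES} 133 (2021).

\bibitem[Bri07]{Bri07} T.~Bridgeland. Stability conditions on triangulated categories. \emph{Ann. of Math.} 166 (2007).

\bibitem[Bri08]{Bri08} T.~Bridgeland. Stability conditions on K3 surfaces. \emph{Duke Math. J.} 141 (2008).

\bibitem[BS]{BS} S.~Bloch and V.~Srinivas. Remarks on correspondences and algebraic cycles. \emph{Amer. J. Math.} 105 (1983).

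\bibitem[Cle]{Cle} H.~Clemens. Curves on generic hypersurfaces. \emph{Ann. Sci. \'Ecole Norm. Sup.} 19 (1986).

\bibitem[DV]{DV} U.~Dutta and N.~Vilches. Contractibility of stability manifolds of surfaces fibered over curves of positive genus. arXiv:2612.23461.

\bibitem[EGA]{EGA} A.~Grothendieck. \'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie. \emph{Publ. Math. IH\'ES} 11 (1961).

\bibitem[FLZ]{FLZ} L.~Fu, C.~Li and X.~Zhao. Stability manifolds of varieties with finite Albanese morphisms. \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem[HMS]{HMS} D.~Huybrechts, E.~Macr\`i and P.~Stellari. Derived equivalences of K3 surfaces and orientation. \emph{Duke Math. J.} 149 (2009).

\bibitem[Ike]{Ike} A.~Ikeda. Mass growth of objects and categorical entropy. \emph{Nagoya Math. J.} 244 (2021).

\bibitem[IU]{IU} A.~Ishii and H.~Uehara. Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces. \emph{J. Differential Geom.} 71 (2005).

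\bibitem[Lan]{Lan} S.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101 (1975).

\bibitem[Mac]{Mac} E.~Macr\`i. Stability conditions on curves. \emph{Math. Res. Lett.} 14 (2007).

\bibitem[MS]{MS} E.~Macr\`i and B.~Schmidt. Lectures on Bridgeland stability. In \emph{Moduli of Curves}, Springer, 2017.

\bibitem[Nor]{Nor} A.~Nordskova. Disconnected $\Stab(X)$ and infinitely many braid group orbits. arXiv:2607.25391.

\bibitem[Ou]{Ou} G.~Ouchi. Connected components of spaces of stability conditions on twisted K3 surfaces. arXiv:2612.44494.

\bibitem[Tod09]{Tod09} Y.~Toda. Deformations and Fourier--Mukai transforms. \emph{J. Differential Geom.} 81 (2009).

\bibitem[Tod14]{Tod14} Y.~Toda. Stability conditions and birational geometry of projective surfaces. \emph{Compos. Math.} 150 (2014).

\bibitem[TX]{TX} R.~Tramel and B.~Xia. Bridgeland stability conditions on surfaces with curves of negative self-intersection. arXiv:1702.06252.

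\bibitem[Vil1]{Vil1} N.~Vilches. Stability conditions on surfaces and contractions of curves. arXiv:2508.07019.

\bibitem[Vil2]{Vil2} N.~Vilches. Some examples of moduli spaces on surfaces via wall-crossing. arXiv:2509.10269.

\end{thebibliography}

\end{document}
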